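\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[definition]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ord}{\operatorname{ord}}

\title{The modular double and exponential growth of quantum invariants\\
of knots and mapping classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Turaev--Viro invariants of every cusped hyperbolic 3-manifold, and of
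every knot exterior of positive simplicial volume, grow exponentially along a sequence of
roots of unity. The lower bound for the rate is the multiple of the volume predicted by
quantum modularity. It follows that the colored Jones polynomials, and hence the finite
type invariants, detect the unknot. It also follows that every pseudo-Anosov mapping class
of a surface with boundary has infinite order in the quantum representations for a set of
levels of positive lower density.
\end{abstract}

\section{Introduction}

In the quantum Teichm\"uller theory of Chekhov and Fock \cite{ChF} and of Kashaev
\cite{Ka2}, mapping classes act by means of Faddeev's quantum dilogarithm \cite{Fa}.
Chekhov and Mazzocco \cite{ChM} extended this action to orbifold surfaces and used it to
order a class of quantum geodesic functions. The quantum dilogarithm has two quasi-periods,
so there are two deformation parameters, $q=e^{\pi i\hbar}$ and $e^{\pi i/\hbar}$. As noted
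in \cite{ChM}, the geodesic functions see only one half of this modular double. At a root
of unity their algebra, the skein algebra, acts on the finite-dimensional spaces of the
Witten--Reshetikhin--Turaev theory, which carry the quantum representations of mapping
class groups \cite{BHMV}.

A basic question is how much hyperbolic geometry survives at roots of unity. The volume
conjecture of Kashaev \cite{Ka1} and of H.~and J.~Murakami \cite{MM} says that the colored
Jones polynomials of a knot grow exponentially at a rate given by its simplicial volume.
Chen and Yang \cite{CY} stated a version for Turaev--Viro invariants, and Zagier's
modularity conjecture \cite{Za} predicts such growth near every root of unity. Andersen,
Masbaum and Ueno \cite{AMU} conjectured that a pseudo-Anosov class has infinite order in
the quantum representations of all large levels.

As far as we know, even exponential growth had been proved only for particular families,
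for example some small knots \cite{Oh,BD}, the fundamental shadow links \cite{BDKY}, and
manifolds obtained from known examples by drilling \cite{DK}. Infinite order was likewise
known for particular families of mapping classes \cite{AMU,EJ,MS,DK}, most recently in the
derived subgroup of the Johnson kernel \cite{De}. Khovanov homology detects the unknot
\cite{KM}. The same statement for the colored Jones polynomials was known as a consequence
of the volume conjecture \cite{MM}.

The noncompact theory is more accessible, because an angle structure on a triangulation
makes a quantum dilogarithm integral convergent and exponentially \emph{small}. This
mechanism is due to Andersen and Kashaev \cite{AK}. Liu, Ming, Sun, Wu and Yang
\cite{LMSWY} applied it to a Turaev--Viro integral built from the noncompact $6j$-symbols
of \cite{TeV}, which is the closest relative of the integral used below. Relations between
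such integrals and sums at roots of unity were found by Garoufalidis and Kashaev \cite{GK},
and they underlie the matrix form of quantum modularity proposed by Garoufalidis and Zagier
\cite{GZ}. These works suggested our approach.

Here we turn smallness of the integral into growth of the sum. Let $\TV(M;N/r)$ be the
Turaev--Viro invariant at $e^{\pi iN/r}$. Let $M$ be a cusped hyperbolic manifold or a
nontrivial knot exterior, and let $\Vol(M)$ be the total volume of its hyperbolic pieces.
We prove that there are constants $d$ and $C$ such that
\begin{equation}\label{main}
\max_{1\le j\le d}\Bigl|\TV\Bigl(M;\frac{N}{2+2jN}\Bigr)\Bigr|
\ \ge\ N^{-C}e^{N\Vol(M)/2\pi}
\end{equation}
for all large odd $N$. This is enough to show that the colored Jones polynomials detect the
unknot, and that every pseudo-Anosov class on a surface with boundary has infinite order at
a positive proportion of the levels. It is not the volume conjecture: we prove no upper
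bound, and we do not control which $j$ attains the maximum.

The proof uses the fact that $q$ does not determine $\hbar$. We construct an integral
$I_\hbar(c)$ that is exponentially small near $c=1$ as $\hbar\to0$, and whose leading polar
coefficients are the state sums at $e^{\pi i/\hbar}$. It satisfies a difference equation in
$c$ whose coefficients depend on $\hbar$ only through $q$. Thus $I_{\hbar+2},
I_{\hbar+4},\dots$ give further solutions of the same equation. The small solution is a
combination of boundedly many of them, with exponentially small coefficients. Comparing
poles shows that one of their state sums is exponentially large.

Section~\ref{s:comb} describes the state sums and bounds their potential by an angle
structure. Section~\ref{s:int} studies the integral, and Section~\ref{s:growth} proves the
growth theorem. In Section~\ref{s:knots} we construct angle structures of the right volume
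on all nontrivial knot exteriors. Section~\ref{s:appl} contains the applications.

\section{Combinatorial description of the Turaev--Viro invariants}\label{s:comb}

\subsection{Sums of quantum factorials}

Throughout, $N/r$ denotes a positive fraction in lowest terms with $N$ odd and $r\ge2$. For
$\hbar>0$ we put $\{m\}=2\sin(\pi m/\hbar)$ and $\{m\}!=\{1\}\cdots\{m\}$. When $\hbar=r/N$
we have $\{r-m\}=\{m\}$, and so
\begin{equation}\label{refl}
\{m\}!\,\{r-1-m\}!=\{r-1\}!=\pm r,\qquad 0\le m\le r-1 .
\end{equation}

\begin{definition}\label{d:datum}
A \emph{datum} consists of finitely many affine functions $L_a$ on $\RR^n$, with linear
parts $\ell_a$, integers $\sigma_a$, and two further affine functions $\nu,\lambda$. All
coefficients are integers, and we require that
\begin{itemize}
\item[(a)] the $\ell_a$ generate the lattice dual to $\ZZ^n$;
\item[(b)] there are $k_1,y_1\in\RR^n$ with $-1<L_a(k_1)<0$ and $-1<\ell_a(y_1)<0$ for all
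$a$.
\end{itemize}
Its \emph{sum}, taken at $\hbar=r/N$, is
\begin{equation}\label{J}
J(N/r)=\sum_{k\in\ZZ^n,\ 0\le L_a(k)\le r-1}(-1)^{\nu(k)}e^{\pi i\lambda(k)/\hbar}
\prod_a\{L_a(k)\}!^{\,\sigma_a}.
\end{equation}
\end{definition}

Let $M$ be a compact oriented 3-manifold whose boundary is a nonempty union of tori, with
an ideal triangulation. Assign an integer $a_e$ to each edge and an integer $z_\Delta$ to
each tetrahedron. Let $T_F$ be half the sum of the $a_e$ around a face $F$, and let
$Q_{\Delta,1},Q_{\Delta,2},Q_{\Delta,3}$ be the half sums around the three quadrilaterals
formed by edges of $\Delta$. Our lattice consists of the assignments for which all $T_F$
are integers. The Turaev--Viro invariant at $e^{\pi iN/r}$ is
\begin{equation}\label{TV}
\begin{split}
\TV(M;N/r)=\sum\ &\prod_e(-1)^{a_e}\{a_e+1\}\
\prod_F(-1)^{T_F}\frac{\prod_{e\subset F}\{T_F-a_e\}!}{\{T_F+1\}!}\\
&\times\prod_\Delta\frac{(-1)^{z_\Delta}\{z_\Delta+1\}!}
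{\prod_{F\subset\Delta}\{z_\Delta-T_F\}!\ \prod_j\{Q_{\Delta,j}-z_\Delta\}!},
\end{split}
\end{equation}
where the arguments of all factorials range over $[0,r-1]$. This is the usual state sum
\cite{TV,BP} with the Racah formula \cite{KL} substituted for each tetrahedron. The
factorials $\{a_e\}!$ cancel. So do the powers of $\{1\}$, because there are as many edges
as tetrahedra. For $r=2$ there is a single term, and
\begin{equation}\label{base}
\TV(M;N/2)=1 .
\end{equation}

Write each $\{a_e+1\}$ as a difference of two exponentials. Then \eqref{TV} becomes a
linear combination, with constant coefficients, of sums \eqref{J} that differ only in
\[
\lambda=-\sum_e\epsilon_e(a_e+1),\qquad \epsilon_e=\pm1 .
\]
Condition (a) holds because the $\ell_a$ include $T_F$, $T_F-a_e$ and $z_\Delta$. For (b)
take $k_1=(a_e=-1,\ z_\Delta=-7/4)$ and $y_1=k_1/4$.

\subsection{Angle structures and the potential}

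On the strip $0\le\re x\le1$ put
\[
f(x)=\re\int_{1/2}^x\log(2\sin\pi u)\,du .
\]
This function is continuous, even in $\im x$, and satisfies $f(1-x)=-f(x)$.

\begin{definition}
The \emph{potential} of a datum is
$U(k)=\sum_a\sigma_af(1+L_a(k))-\pi\im\lambda(k)$. The datum \emph{has depth} $V$ if there
is $k_0\in\RR^n$ with $-1\le L_a(k_0)\le0$ for all $a$ and $U(k_0+it)\le-V$ for all
$t\in\RR^n$.
\end{definition}

\begin{definition}
An \emph{angle structure} assigns nonnegative angles $\theta_1,\theta_2,\theta_3$ with sum
$\pi$ to the three pairs of opposite edges of each tetrahedron, so that the angles around
each edge add up to $2\pi$. Its \emph{volume} is the sum over the tetrahedra of
$\Lambda(\theta_1)+\Lambda(\theta_2)+\Lambda(\theta_3)$, where
$\Lambda(\theta)=-\int_0^\theta\log|2\sin u|\,du$.
\end{definition}

Zero angles are allowed. A tetrahedron with a zero angle has volume zero.

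\begin{lemma}\label{l:leg}
Let $0\le p\le\frac12$ and $|\psi|\le\frac\pi2-\pi p$. Then for all real $t$
\[
f(p+it)\le-\frac{D(p,\psi)}{2\pi}-\psi t,\qquad
D(p,\psi)=\Lambda(2\pi p)+\Lambda(\tfrac\pi2-\pi p+\psi)+\Lambda(\tfrac\pi2-\pi p-\psi).
\]
\end{lemma}

\begin{proof}
By continuity we may assume that the conditions on $p$ and $\psi$ are strict. We have
$\partial_tf(p+it)=-\arctan(\cot\pi p\,\tanh\pi t)$. Hence $f(p+it)+\psi t$ is concave in
$t$, and its maximum $G(\psi)$ is attained at
\[
t=\frac1{2\pi}\log\frac{\cos(\pi p-\psi)}{\cos(\pi p+\psi)}=-\frac{\partial_\psi D}{2\pi}.
\]
This value of $t$ is $G'(\psi)$. Finally $G(0)=f(p)=-\Lambda(\pi p)/\pi$, and
$D(p,0)=2\Lambda(\pi p)$ by the duplication formula. So $G=-D/2\pi$.
\end{proof}

Note that $D(p,\psi)=0$ at both ends of the range of $\psi$.

\begin{prop}\label{p:depth}
If the triangulation has an angle structure of volume $v$, then each datum occurring in
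\eqref{TV} has depth $v/\pi$.
\end{prop}

\begin{proof}
Fix the signs $\epsilon_e$. We take $\re a_e=-1$ and $\re z_\Delta=-\frac32-p_\Delta$, with
$p_\Delta\in[0,\frac12]$ to be chosen, and write $t_e=\im a_e$. The faces contribute
nothing to $U$, since $f(\frac12+it)=0$. The function $\lambda$ contributes
$\pi\sum_e\epsilon_et_e$. The angles around each edge add up to $2\pi$, so it suffices to
bound the contribution of one tetrahedron by
\begin{equation}\label{tet}
U_\Delta\le-\frac1\pi\sum_{j=1}^3\Lambda(\theta_j)
-\frac12\sum_{e\subset\Delta}\epsilon_e\theta_et_e .
\end{equation}

Let $e_1,e_2,e_3$ bound a face of $\Delta$, and let $\bar e_j$ be opposite to $e_j$. Put
$u_j=(t_{e_j}+t_{\bar e_j})/4$, $w_j=(t_{e_j}-t_{\bar e_j})/4$ and
$\zeta=\im z_\Delta-u_1-u_2-u_3$. Then, with $p=p_\Delta$,
\[
U_\Delta=\sum_s\Bigl[f\bigl(p+i(s\cdot w-\zeta)\bigr)
+f\bigl(\tfrac12-p+i(s\cdot u+\zeta)\bigr)\Bigr],
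\]
where $s$ runs over the four vectors in $\{\pm1\}^3$ with $s_1s_2s_3=1$. The linear form
$\frac12\sum\epsilon_e\theta_et_e$ equals $2\sum_j\epsilon_j\theta_jx_j$, where
$\epsilon_j=\epsilon_{e_j}$ and each $x_j$ is $u_j$ or $w_j$. The expression for $U_\Delta$
is symmetric under $(p,w,\zeta)\leftrightarrow(\frac12-p,u,-\zeta)$, so we may assume that
$x_1=w_1$ and $x_2=w_2$. We apply Lemma~\ref{l:leg} to the first and second terms in the
bracket, with slopes $\psi_s$ and $\psi'_s$. In both cases below the linear terms add up to
the one in \eqref{tet}. It remains to see that the eight values of $D$ add up to
$2\sum_j\Lambda(\theta_j)$.

Suppose that $x_3=u_3$. Take $2\pi p=\theta_3$,
$\psi_s=\frac12(s_1\epsilon_1\theta_1+s_2\epsilon_2\theta_2)$ and
$\psi'_s=\frac12s_3\epsilon_3\theta_3$. Two slopes are $\pm\frac12(\theta_1-\theta_2)$, and
each gives $D=\sum_j\Lambda(\theta_j)$. The other six lie at the ends of their ranges.

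Suppose that $x_3=w_3$. Changing the signs of two of the $w_j$, or of all variables,
preserves $U_\Delta$, so we may assume that all $\epsilon_j=1$. For
$0\le\omega\le\min\theta_j$ take $2\pi p=\omega$, $\psi_s=\frac12(s\cdot\theta-\omega)$ and
$\psi'_s=-\frac12\omega$. The values of $D$ add up to
\[
3\Lambda(\omega)+\sum_j\Lambda(\theta_j-\omega)-\sum_j\Lambda(\theta_j).
\]
If some $\theta_j$ vanishes, take $\omega=0$. Otherwise take the Brocard angle, given by
$\cot\omega=\sum_j\cot\theta_j$. It satisfies
\[
\sin(\theta_j-\omega)=\frac{\sin\omega\,\sin^3\theta_j}{\sin\theta_1\sin\theta_2\sin\theta_3},
\qquad\text{hence}\qquad \prod_j\sin(\theta_j-\omega)=\sin^3\omega .
\]
These identities say that
$3\Lambda(\omega)+\sum\Lambda(\theta_j-\omega)-3\sum\Lambda(\theta_j)$ has zero
differential on the triangle $\sum\theta_j=\pi$. It tends to zero at the boundary of the
triangle, so it vanishes, as required.
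\end{proof}

\section{Quantum dilogarithm integrals}\label{s:int}

\subsection{The double sine function}

We use the quantum dilogarithm in the form of the double sine function. For
$0<\re x<1+\hbar$ it is given by
\begin{equation}\label{S}
\log S(x)=\int_0^\infty\Bigl(\frac{\sinh((1+\hbar-2x)u)}{2\sinh u\,\sinh\hbar u}
-\frac{1+\hbar-2x}{2\hbar u}\Bigr)\frac{du}u .
\end{equation}
The following properties are standard \cite{Ru,KLS}.
\begin{itemize}
\item $S$ is meromorphic in $(\hbar,x)$, and $S(x+\hbar)=2\sin(\pi x)S(x)$,
$S(x+1)=2\sin(\pi x/\hbar)S(x)$.
\item Its poles are the points $-m-m'\hbar$ with $m,m'\in\ZZ_{\ge0}$, counted with
multiplicity. For irrational $\hbar$,
\begin{equation}\label{res}
\lim_{x\to0}xS(x-m)=\frac{\sqrt\hbar}{2\pi}\,\frac{(-1)^m}{\{m\}!}.
\end{equation}
\item $\log S(x)=\mp\frac{\pi i}{2\hbar}\bigl(x-\frac{1+\hbar}2\bigr)^2+O(1)$ for
$x=x_0+i\sqrt\hbar\,t$ and $t\to\pm\infty$. This is locally uniform in $x_0$ and in
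$\hbar$, which may be complex and close to the positive axis.
\end{itemize}

For $\hbar>0$, $p\in[0,1]$ and $t=\im x$, define an error term $E$ by
\begin{equation}\label{est}
\hbar\log|S(x)|=f(p+it)+\pi\bigl(\re x-\tfrac\hbar2-p\bigr)|t|+\hbar E .
\end{equation}

\begin{lemma}\label{l:S}
\textup{(i)} For fixed $\hbar$, the term $E$ is bounded above in each vertical strip, away
from the poles of $S$.

\textup{(ii)} Let $\hbar\to0$, with $\frac\hbar2\le\re x\le1+\frac\hbar2$ and
$\re x-p=O(\hbar)$. Then $E=O(\log\hbar^{-1})$ uniformly in $t$. Each partial derivative of
$\log S$ in $\hbar$ and $x$ is bounded by a polynomial in $\hbar^{-1}$ and $|t|$.
\end{lemma}

\begin{proof}
Part (i) follows from the asymptotics of $S$ and from
$f(p+it)=\pi(p-\frac12)|t|+O(1)$. For (ii) we use the identity
\[
\hbar\log|S(x+\tfrac\hbar2)|=\int_\RR f(x+i\hbar\xi)\,\frac{\pi\,d\xi}{2\cosh^2\pi\xi},
\qquad 0\le\re x\le1 .
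\]
It follows from \eqref{S}, because
$f(x)=\re\int_0^\infty\bigl(\frac{\sinh((1-2x)u)}{2u\sinh u}-\frac{1-2x}{2u}\bigr)\frac{du}u$
and the mean of $e^{2i\hbar\xi u}$ for the above density is $\hbar u/\sinh\hbar u$. The
bound for $E$ now follows from
\[
|\partial_tf(p+it)|\le\tfrac\pi2,\qquad
\log\sin\pi p\le\partial_pf(p+it)-\pi|t|\le\log2 .
\]
For the derivatives, differentiate \eqref{S} under the integral sign. On $u\le1$ use
Taylor's formula. On $u\ge1$ the first term in the bracket is $O(\hbar^{-1}e^{-\hbar u})$,
and each differentiation costs a factor $O(u+\hbar^{-1})$.
\end{proof}

\subsection{The integral and its size}

Fix a datum of depth $V$. For an integer $B>n$ put
\[
\alpha_a=B+\max(-\sigma_a,0),\qquad \beta_a=B+\max(\sigma_a,0),\qquad
\nu'=\nu+\sum_a\sigma_aL_a,
\]
\[
g(k,c)=e^{\pi i\nu'(k)+\pi i\lambda(k)/\hbar}
\prod_aS(-L_a(k))^{\alpha_a}\,S(c+L_a(k))^{\beta_a}.
\]
The $B$ extra pairs of factors correspond to the constant \eqref{refl}. They serve to make
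all our integrals converge.

Choose $\varepsilon>0$ with $-1+2\varepsilon\le L_a(k_1)\le-2\varepsilon$ for all $a$. Write
$h=1+\hbar-\re c$, and let $\mathcal U$ be the convex set of pairs
$(\kappa,c)\in\RR^n\times\CC$ with
\[
h>\hbar/2,\qquad|\kappa-k_0|<C_1h .
\]
If $\re c<1-\varepsilon$, then $1+|\re c|\le2h/\varepsilon$. We can therefore fix $C_1$,
independently of $B$ and $\hbar$, so large that $C_1>|k_1-k_0|/\varepsilon$ and that, for
every such $c$, the slice of $\mathcal U$ contains the unit neighborhoods of
\begin{itemize}
\item the point $k_1$ and the polytope $\{0\le L_a\le|\re c|+1\}$;
\item for each set of arguments $-L_a$, $\re c+L_a$ with independent linear parts, some
point at which they all equal $1$.
\end{itemize}

For $1-2\varepsilon<\re c<1+\hbar/2$ we define
\begin{equation}\label{I}
I_\hbar(c)=\int_{\RR^n}g(\kappa+it,c)\,dt,\qquad
(\kappa,c)\in\mathcal U,\quad -\re c<L_a(\kappa)<0 .
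\end{equation}
The allowed $\kappa$ form a convex set. It contains
$\kappa_c=k_0+\min(1,h/\varepsilon)(k_1-k_0)$. We also put
\[
u_m(\hbar,\delta)=I_\hbar(1-m\hbar+\delta),\qquad m=0,1,2,\dots
\]

\begin{lemma}\label{l:size}
If $B$ is large enough, the following hold.

\textup{(i)} For fixed $\hbar$ we have $g(\kappa+it,c)=O(e^{-|t|})$ away from the poles of
the factors, locally uniformly on $\mathcal U$. So \eqref{I} converges and does not depend
on $\kappa$.

\textup{(ii)} For fixed $m$, the function $u_m$ and each of its partial derivatives is
$O(\hbar^{-C}e^{-V/\hbar})$ at $\delta=0$ as $\hbar\to0$. Here $C$ depends on $m$ and on
the derivative.
\end{lemma}

\begin{proof}
Apply \eqref{est} with $p=-L_a(k_0)$ to $S(-L_a)$, and with $p=1+L_a(k_0)$ to $S(c+L_a)$.
Since $\beta_a-\alpha_a=\sigma_a$, we get
\[
\hbar\log|g|=U(k_0+it)
+\pi\sum_a\bigl(\sigma_a\ell_a(\kappa-k_0)+\tfrac12\sigma_a\hbar-\beta_ah\bigr)|\ell_a(t)|
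-\pi\hbar\im\nu'(\kappa+it)+\hbar E',
\]
where $E'$ is the sum of the error terms. On $\mathcal U$ both $|\kappa-k_0|$ and $\hbar$
are $O(h)$, and the $\ell_a$ span the dual space. So for large $B$, chosen independently of
$\hbar$ and $c$,
\[
\log|g|\le-V/\hbar-|t|+E' .
\]
Part (i) follows from Lemma~\ref{l:S}(i). For (ii) take $c=1-m\hbar$ and $\kappa=\kappa_c$.
Then $h=(m+1)\hbar$, and the real part of each argument lies in $[\hbar,1]$ and is within
$O(\hbar)$ of the corresponding $p$. Differentiate under the integral sign, keeping
$\kappa$ fixed, and apply Lemma~\ref{l:S}(ii).
\end{proof}

From now on $B$ is fixed.

\subsection{Analytic continuation and the leading poles}

\begin{lemma}\label{l:cont}
The function $I_\hbar(c)$ extends meromorphically to a neighborhood in $\CC^2$ of the set
$\{\hbar>0,\ \re c<1+\hbar/2\}$. Its polar set is a locally finite union of complex lines,
none of the form $\hbar=\mathrm{const}$.
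\end{lemma}

\begin{proof}
For complex $\hbar$ near the positive axis we integrate the form $i^{-n}g\,dk$ over
$\kappa+i\sqrt\hbar\,\RR^n$, and likewise for the other integrals in this proof. The
asymptotics of $S$ show that the exponential decay persists. Hence \eqref{I} is holomorphic
in $(\hbar,c)$.

Now restrict $\hbar$ to a compact interval, and $c$ to a bounded convex region in
$\re c<1-\varepsilon$ that meets the strip $\re c>1-2\varepsilon$. Only finitely many poles
of $S$ are then relevant on $\mathcal U$. So $g=\mathcal E/\prod_iD_i$, where $\mathcal E$
is holomorphic and exponentially decaying on the tube over $\mathcal U$. Each
\emph{denominator} $D_i$ is $-L_a(k)+m+m'\hbar$ or $c+L_a(k)+m+m'\hbar$ with $m,m'\ge0$,
repeated $\alpha_a$ or $\beta_a$ times respectively.

We expand $1/\prod D_i$ in partial fractions. Order the denominators once and for all.
Suppose that distinct denominators $D_1,\dots,D_s$ of a fraction, listed in this order,
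satisfy a relation $\sum n_iD_i=\Delta(\hbar,c)$ with nonzero constants $n_i$ and with
$\Delta$ independent of $k$. Multiply the fraction by
\begin{equation}\label{moves}
1=\sum_i\frac{n_iD_i}\Delta\quad\text{if }\Delta\not\equiv0,\qquad\qquad
1=-\sum_{i>1}\frac{n_iD_i}{n_1D_1}\quad\text{if }\Delta\equiv0 .
\end{equation}
The first move lowers the number of denominators by one. The second keeps this number and
replaces a denominator by an earlier one. So the process stops, and in each resulting
fraction the distinct denominators have independent linear parts.

For $\re c>1-2\varepsilon$ we integrate term by term over $k_1+i\RR^n$, where all
denominators have positive real part. For a single term, the points $\kappa$ in the slice
of $\mathcal U$ at which its own denominators have positive real part form a convex set. By
the choice of $C_1$ this set is nonempty for every $c$. The integral of $\mathcal E$ times
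the fraction over any corresponding plane is a holomorphic function of $(\hbar,c)$. This
gives the continuation, with poles only on the lines $\Delta=0$. A line
$\hbar=\mathrm{const}$ meets the strip where $I$ is holomorphic, so it is not polar.
\end{proof}

Put $A=\sum_a(\alpha_a+\beta_a)$ and $P=A-n>0$.

\begin{lemma}\label{l:pole}
There is a constant $\gamma>0$ such that, for irrational $\hbar>0$ and integer $r\ge2$,
\begin{equation}\label{top}
\lim_{\delta\to0}\delta^PI_\hbar(1-r+\delta)=
\gamma\,(-1)^{(r-1)\sum\beta_a}\Bigl(\frac{\sqrt\hbar}{2\pi}\Bigr)^{A}
\sum_k\frac{(-1)^{\nu(k)}e^{\pi i\lambda(k)/\hbar}}
{\prod_a\{L_a(k)\}!^{\,\alpha_a}\{r-1-L_a(k)\}!^{\,\beta_a}},
\end{equation}
with the same range of summation as in \eqref{J}.
\end{lemma}

\begin{proof}
Fix $\hbar$ and put $c=1-r+\delta$. The poles of $S$ are simple, so at $\delta=0$ at most
$A$ denominators vanish at any point $k$. Exactly $A$ vanish when all $L_a(k)$ and
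$r-1-L_a(k)$ lie in $\ZZ_{\ge0}+\hbar\ZZ_{\ge0}$. By irrationality and condition (a), this
means that $k$ is a summation point. At any other point at most $A-B<P$ denominators
vanish.

Suppose that the denominators of a fraction have no common zero at $\delta=0$. Then some
linear combination of them is independent of $k$ and nonzero at $\delta=0$. Repeating the
first move in \eqref{moves}, we obtain
\[
\frac1{\prod D_i}=\sum_{\mathcal F}\frac{\rho_{\mathcal F}(\delta)}{\prod_{i\in\mathcal F}D_i}.
\]
Here each $\rho_{\mathcal F}$ is regular at $0$, and each $\mathcal F$ is a subfamily of
the denominators with a common zero at $\delta=0$. Further moves \eqref{moves} produce at
most $|\mathcal F|$ factors $\delta^{-1}$. So only the families $\mathcal F(k^*)$ of all
denominators vanishing at a summation point $k^*$ can contribute to \eqref{top}. Comparing
the terms of degree $-A$ at $(k,\delta)=(k^*,0)$, we see that the value of
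$\rho_{\mathcal F(k^*)}\mathcal E$ at this point is the value of
$g\prod_{i\in\mathcal F(k^*)}D_i$. By \eqref{res}, that is the term $k=k^*$ on the right of
\eqref{top}, without $\gamma$.

The denominators in $\mathcal F(k^*)$ are $-\ell_a(k-k^*)$ and $\delta+\ell_a(k-k^*)$. For
small $\delta>0$ they all have positive real part on $k^*+\delta y_1+i\RR^n$. This plane is
therefore allowed for every fraction derived from $\mathcal F(k^*)$, and the continued
integral is the integral over it. Substitute $k=k^*+\delta(y_1+it)$. By dominated
convergence we obtain \eqref{top}, with
\[
\gamma=\int_{\RR^n}\prod_a\bigl(-\ell_a(y_1+it)\bigr)^{-\alpha_a}
\bigl(1+\ell_a(y_1+it)\bigr)^{-\beta_a}\,dt .
\]
Write each factor as $x^{-\alpha}=\Gamma(\alpha)^{-1}\int_0^\infty s^{\alpha-1}e^{-xs}ds$.
The integrand becomes the Fourier transform of the image of a positive density on an open
orthant under the map $(s,s')\mapsto\sum_a(s'_a-s_a)\ell_a$. This linear map is onto, and
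its kernel meets the open orthant. So the image density is positive at the origin, and
$\gamma>0$ by Fourier inversion.
\end{proof}

As $\hbar\to r/N$, the right side of \eqref{top} tends by \eqref{refl} to
\begin{equation}\label{limit}
\pm\gamma\Bigl(\frac{\sqrt{r/N}}{2\pi}\Bigr)^{A}r^{-\sum\beta_a}\,J(N/r),
\end{equation}
with a sign that does not depend on $\lambda$.

\subsection{The difference equation}

The next lemma is the standard argument for hypergeometric recurrences \cite{WZ,We}.

\begin{lemma}\label{l:rec}
There are polynomials $b_0,\dots,b_s$ in two variables, independent of $\hbar$ and with
$b_0\ne0$, such that
\begin{equation}\label{rec}
\sum_{l=0}^sb_l(e^{\pi i\hbar},e^{\pi ic})\,I_\hbar(c+l\hbar)=0
\end{equation}
as an identity of meromorphic functions for $\re c+s\hbar<1+\hbar/2$.
\end{lemma}

\begin{proof}
Put $q=e^{\pi i\hbar}$, $X=e^{\pi ic}$, and let $Y_1,\dots,Y_n$ be the exponentials of
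$\pi i$ times the coordinates of $k$. A shift of $k$ by an element of $\hbar\ZZ^n$
multiplies $e^{\pi i\lambda(k)/\hbar}$ by a sign. By the first functional equation of $S$,
the ratios
\[
g(k+\hbar j,c+\hbar l)/g(k,c),\qquad (j,l)\in\{0,\dots,H\}^{n}\times\{0,\dots,H\},
\]
are therefore fixed rational functions of $q,X,Y$. After multiplication by a common
denominator they are Laurent polynomials in $Y$ of degree $O(H)$. They lie in a space of
dimension $O(H^n)$ over $\CC(q,X)$, and there are $(H+1)^{n+1}$ of them. So for large $H$
there are polynomials $p_{j,l}(q,X)$, not all zero, with
$\sum p_{j,l}\,g(k+\hbar j,c+\hbar l)=0$.

Let $I_\hbar(c,\mu)$ be the integral of $e^{\mu\cdot k}g$, for small $\mu\in\CC^n$. When
$\hbar$ is small and $c$ is near $1-\frac32\varepsilon$, the plane $k_1+i\RR^n$ may be
shifted by $\hbar j$. Thus
\[
\sum_{j,l}p_{j,l}\,e^{-\hbar\mu\cdot j}\,I_\hbar(c+l\hbar,\mu)=0 .
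\]
Take a monomial $j^{\mathbf m}$ of least degree for which the polynomials
$b_l=\sum_jj^{\mathbf m}p_{j,l}$ are not all zero. Applying $\partial_\mu^{\mathbf m}$ at
$\mu=0$ gives $\sum_lb_lI_\hbar(c+l\hbar)=0$. Shift $c$ and multiply by a power of $q$ to
arrange that $b_0\ne0$. The identity extends by Lemma~\ref{l:cont}.
\end{proof}

\section{Growth along roots of unity}\label{s:growth}

\begin{theorem}\label{t:gen}
Let $J$ be a linear combination, with constant coefficients, of the sums of finitely many
data that differ only in $\lambda$ and all have depth $V$. There are constants $d$ and $C$
such that, whenever $N/r\ge C$,
\[
|J(N/r)|\le(N/r)^{C}e^{-VN/r}\max_{1\le j\le d}\Bigl|J\Bigl(\frac N{r+2jN}\Bigr)\Bigr| .
\]
\end{theorem}

\begin{proof}
We use the same $B$ and the same $s$ for all the data. Let $D$ exceed the degree in $X$ of
each of their polynomials $b_0(q,X)$.

\emph{Step 1: a relation among initial values.} Let $\mathbf v(\hbar)$ be the vector of all
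partial derivatives of order less than $D$ of $u_0,\dots,u_{s-1}$ at $(\hbar,0)$, for all
the data. These functions are holomorphic at $(\hbar,0)$ for small $\hbar$. By
Lemma~\ref{l:cont} they are so for all $\hbar$ outside a closed discrete subset of
$(0,\infty)$, and $\mathbf v$ is meromorphic along $(0,\infty)$. By Lemma~\ref{l:size},
$\mathbf v(\hbar)=O(\hbar^{-C}e^{-V/\hbar})$ as $\hbar\to0$.

Let $d$ be least such that $\mathbf v(\hbar),\mathbf v(\hbar+2),\dots,\mathbf v(\hbar+2d)$
are linearly dependent over the field of meromorphic functions along $(0,\infty)$. The
first $d$ of them have a maximal minor that is not identically zero. Replacing $\hbar$ by
$\hbar+2$, we see that the same holds for the last $d$. Hence
\begin{equation}\label{dep}
\mathbf v(\hbar)=\sum_{j=1}^dc_j(\hbar)\,\mathbf v(\hbar+2j).
\end{equation}
The vectors $\mathbf v(\hbar+2j)$ with $j\ge1$ are meromorphic \emph{at} $\hbar=0$. So
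their entries, and the inverse of the minor, are bounded by a power of $\hbar^{-1}$.
Cramer's rule gives, with a larger $C$,
\begin{equation}\label{small}
c_j(\hbar)=O(\hbar^{-C}e^{-V/\hbar}).
\end{equation}
If $d=0$, the sum in \eqref{dep} is empty, and the remaining steps show that $J(N/r)=0$.

\emph{Step 2: propagation.} Fix $\hbar=r/N$. For small $\hbar$, the relation \eqref{dep}
holds at $\hbar$, the functions $u_0,\dots,u_{s-1}$ are holomorphic at all points
$(\hbar+2j,0)$ with $0\le j\le d$, and $b_0(q,X)$ is a nonzero polynomial in $X$ for
$q=e^{\pi i\hbar}$. For each datum consider the meromorphic germs at $\eta=\delta=0$
\[
w_m(\eta,\delta)=u_m(\hbar+\eta,\delta)-\sum_{j=1}^dc_j(\hbar)\,u_m(\hbar+2j+\eta,\delta).
\]
The $c_j(\hbar)$ are constants here. Replacing $\hbar$ by $\hbar+2j$ changes neither
$e^{\pi i\hbar}$ nor $e^{\pi i(1-m\hbar+\delta)}$. So by \eqref{rec} all the summands obey
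the same recurrence, and
\begin{equation}\label{wrec}
\sum_{l=0}^sb_l\bigl(qe^{\pi i\eta},\,-q^{-m}e^{\pi i(\delta-m\eta)}\bigr)\,w_{m-l}=0,
\qquad m\ge s .
\end{equation}

Let $\ord$ denote the order of vanishing at the origin, extended to meromorphic germs as a
valuation. By \eqref{dep}, $\ord w_m\ge D$ for $m<s$. The order of the coefficient of $w_m$
in \eqref{wrec} is at most its order on the line $\eta=0$, which is the multiplicity of
$-q^{-m}$ as a root of $b_0(q,X)$. We may assume that $s\ge1$. The numbers $q^{-m}$ with
$1\le m\le N$ are distinct, so these multiplicities add up to less than $D$. By induction
on $m$,
\[
\ord w_N\ge0 .
\]

\emph{Step 3: comparison of poles.} Put $r_j=r+2jN$, so that $\hbar+2j=r_j/N$ and
\[
u_N(\hbar+2j+\eta,\delta)=I_{\hbar+2j+\eta}(1-r_j+\delta-N\eta).
\]
By Lemmas~\ref{l:cont} and~\ref{l:pole}, the germ $(\delta-N\eta)^Pw_N$ is a holomorphic
germ divided by a product of linear forms, none proportional to $\delta-N\eta$. Its order
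is at least $P>0$. So its restriction to the line $\delta=N\eta$ tends to $0$ with $\eta$.
Let $\eta\to0$ through irrational real numbers. By Lemma~\ref{l:pole} and \eqref{limit},
\[
J(N/r)=\sum_{j=1}^d\pm\,c_j(\hbar)\,(r_j/r)^{A/2-\sum\beta_a}\,J(N/r_j).
\]
The coefficients are the same for all the data, so the relation holds for their linear
combination. Since $r_j/r=1+2j/\hbar$, the theorem follows from \eqref{small}.
\end{proof}

\begin{remark}
Take $n=1$, $L(k)=k$, $\sigma=-2$ and $\nu=\lambda=0$. Then $r^2J(N/r)$ is the Kashaev
invariant of the figure-eight knot. With $k_0=-1/6$ the depth is
$2\Lambda(\pi/6)/\pi=\Vol/2\pi$. This is the exact exponent in Zagier's modularity
conjecture, which is a theorem for this knot \cite{BD,GZ}.
\end{remark}

Theorem~\ref{t:gen}, Proposition~\ref{p:depth} and \eqref{base} give the following.

\begin{theorem}\label{t:TV}
Suppose that $M$ has an ideal triangulation with an angle structure of volume $v$. There
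are constants $d$ and $C$ such that, whenever $N/r\ge C$,
\[
\max_{1\le j\le d}\Bigl|\TV\Bigl(M;\frac N{r+2jN}\Bigr)\Bigr|
\ge(N/r)^{-C}e^{vN/\pi r}\,|\TV(M;N/r)| .
\]
For $r=2$ the last factor is $1$.
\end{theorem}

A cusped hyperbolic manifold has such a triangulation with $v=\Vol(M)$. One subdivides the
Epstein--Penner polyhedra \cite{EP} into ideal tetrahedra, and inserts tetrahedra with
angles $(\pi,0,0)$ where two subdivisions of a face disagree \cite{PP}. This proves
\eqref{main} in the hyperbolic case.

\section{Angle structures on knot exteriors}\label{s:knots}

\subsection{Angled spines}

We pass to the dual language of simple spines \cite{Ma}. A simple polyhedron is locally a
plane, three half-planes meeting along a singular edge, or the cone on the 1-skeleton of a
tetrahedron. The components of its nonsingular part are its \emph{regions}. At each vertex
six corners of regions meet, in three opposite pairs. If $X$ is a spine of $M$, then $M$ is
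the mapping cylinder of a map $\partial M\to X$, and the two sides of the regions tile
$\partial M$.

\begin{definition}
An \emph{angled spine} is a simple spine with nonempty singular set, together with
nonnegative angles of sum $\pi$ on the three pairs of corners at each vertex, such that the
angles of each region $R$ add up to $2\pi\chi(R)$. Its volume is the sum of $\Lambda$ over
the three angles at all vertices.
\end{definition}

One should think of these as the \emph{exterior} angles of Euclidean polygons.

\begin{lemma}\label{l:lune}
If $M$ has an angled spine, it has an ideal triangulation with an angle structure of the
same volume.
\end{lemma}

\begin{proof}
Each region has $\chi\ge0$, so it is a disc, an annulus or a M\"obius band. In the last two
cases perform a lune move along an arc that cuts the region into a disc. This creates a
bigon and two vertices, at each of which the bigon is opposite to the cut region. Give the
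angle $\pi$ to this pair and $0$ to the others. The angle conditions and the volume are
preserved. In the end all regions are discs. Each has a corner, so there is no singular
circle without vertices. The spine is then dual to an ideal triangulation \cite{Ma}.
\end{proof}

\begin{definition}\label{d:flat}
Let $\partial M$ be a torus. An angled spine is \emph{flat} if $\partial M$ has a Euclidean
metric with the following properties. There are finitely many \emph{spots} in the spine,
containing all its vertices, whose preimages in $\partial M$ can be taken to be arbitrarily
small neighborhoods of finitely many points. Outside the spots the singular edges appear on
$\partial M$ as geodesics, and the two sides of each region are identified by an isometry.
Regions of zero width, bounded by two copies of a geodesic, are allowed. Each time a region
enters a spot, it does so in a disc, and the angles it receives there add up to the angle
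through which its boundary turns.
\end{definition}

Let $\Gamma\subset\partial M$ be a simple closed geodesic, or a trivalent graph with
geodesic edges and convex complementary cells. We allow edges of length zero, with
prescribed directions, provided that they form trees. The three exterior angles of the
cells at a vertex of $\Gamma$ add up to $\pi$. The mapping cylinder of $\Gamma\to X$
consists of one \emph{wall} for each edge or circle of $\Gamma$.

\begin{lemma}\label{l:walls}
Let $X$ be flat. After a small isotopy of $\Gamma$, the union of $X$ and the walls is a
simple polyhedron with free boundary $\Gamma$, and angles can be assigned to its new
vertices so that
\begin{itemize}
\item[\textup{(a)}] a vertex of $\Gamma$ gives a vertex with its three exterior angles;
\item[\textup{(b)}] every other new vertex has volume $0$ and gives the angle $0$ to the
walls;
\item[\textup{(c)}] every region other than a wall satisfies the angle condition.
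\end{itemize}
\end{lemma}

\begin{proof}
Translate $\Gamma$ so that it misses the spots and crosses the singular edges transversally.
Its image in a region consists of straight segments, drawn from both sides. They cut the
region into polygonal pieces. Give each new corner of a piece its exterior angle. Then (c)
is the Gauss--Bonnet formula.

There are three kinds of new vertices. At a vertex of $\Gamma$ each wall is opposite to one
of the three sectors and receives its angle. Where segments drawn from the two sides cross,
the four quadrants have angles $\phi,\pi-\phi,\phi,\pi-\phi$, and the two walls receive
$0$. Where $\Gamma$ crosses a singular edge, the same holds for the four quadrants seen on
$\partial M$, and the wall and the third sheet receive $0$. This gives (a) and (b).

Some edges may have length zero, or the two drawings may fail to be in general position.
In that case make an arbitrarily small piecewise linear perturbation, and use the limiting
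values of the angles.
\end{proof}

\subsection{Gluing along annuli and tori}

\begin{prop}\label{p:knots}
The exterior $M$ of a nontrivial knot has a flat angled spine of volume $\Vol(M)$.
\end{prop}

\begin{proof}
We use the structure of the torus decomposition of knot exteriors \cite{Bu}. If the piece
containing $\partial M$ is Seifert fibered, the knot is a torus knot, a cable or a
connected sum. Then $M=M_1\cup M_2$ along an annulus, where each $M_i$ is either a
nontrivial knot exterior or a solid torus around which the annulus winds $p\ge2$ times.
Otherwise that piece $Y$ is hyperbolic, and $M$ is obtained by gluing nontrivial knot
exteriors $M_i$ to the other boundary tori of $Y$, if there are any. In both cases the
knots of the $M_i$ have smaller bridge number \cite{Sch}. We argue by induction, and let
$X_i$ be their flat spines.

\emph{Gluing along an annulus.} If $M_i$ is a knot exterior, choose a closed geodesic on
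$\partial M_i$ parallel to the annulus, and rescale so that it has length $1$. Attach its
wall to $X_i$ by Lemma~\ref{l:walls}, and give the wall a product metric.

If $M_i$ is a solid torus, take a product annulus of circumference $1$ with one end wrapped
$p$ times around the core. For $p>3$ this is not simple, since $p$ sheets meet along the
core. Resolve the core by a triangulation of the dual $p$-gon, so that the diagonals become
regions of zero width. Inside one spot, join this triangulation to its image under the
monodromy by flips. Each flip is a vertex, and we give the angle $\pi$ to its two
diagonals. Every new region is then a strip with $\pi$ at both ends, or has $\chi=0$ and
only zero angles.

Now glue the free ends of the two annuli. The result is an angled spine of $M$, and the
volumes add. Its singular set is nonempty, since a closed surface is not a spine of a knot
exterior. The torus $\partial M$ is a cyclic union of Euclidean annuli with geodesic
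boundaries of length $1$. So the spine is flat.

\emph{The hyperbolic piece.} Call the cusp of $Y$ at $\partial M$ outer, and the others
inner. Take the cut locus of a family of horoball neighborhoods, with the inner ones very
small. It is dual to an Epstein--Penner decomposition \cite{EP}. A face between two outer
horoballs projects to the outer horotorus, from its two sides, as two isometric convex
polygons. Their exterior angles are the dihedral angles of the dual polyhedra. As the inner
horoballs shrink, the faces bordering them project into arbitrarily small neighborhoods of
finitely many points.

Put an inner cusp at infinity in the upper half-space, with translation lattice
$\mathcal L$. Let $W\subset\RR^2$ be the set of centers of the largest outer horoballs. Far
up the cusp the nearest outer horoball is the one whose center in $W$ is nearest. So the
polyhedra at this cusp are the cones from infinity over the Delaunay cells of $W$, as in
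\cite{GS}. We subdivide their union to fit the metric on $\partial M_i$.

The gluing map is isotopic to an affine map. Thus $\partial M_i$ is isometric to
$\RR^2/G\mathcal L$, compatibly with the markings, for a positive definite symmetric matrix
$G$. Put $G_\tau=(1-\tau)\mathrm{Id}+\tau G$. Let $\mathcal D_\tau$ be the subdivision of
the plane given by the lower convex hull of the points $(w,\langle G_\tau w,w\rangle)$,
$w\in W$. It is $\mathcal L$-periodic, and $\mathcal D_0$ is the Delaunay subdivision. It
changes only finitely often for $0\le\tau\le1$, because its cells have bounded diameter and
each cell occurs for an interval of $\tau$.

On the vertices of a cell of $\mathcal D_\tau$ with $\tau>0$, the function
$\langle G_{\tau'}w,w\rangle$ equals $(1-\tau'/\tau)|w|^2$ plus an affine function. So just
before time $\tau$ the cell is subdivided by the lower hull of the points $(w,|w|^2)$, and
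just after by their upper hull. In the paraboloid model of hyperbolic space, these are the
two sides of the ideal polyhedron spanned by the vertices, and the upper one faces
infinity. The union of the original cones therefore splits into convex ideal polyhedra and
the cones over the cells of $\mathcal D_\tau$, for $\tau$ slightly less than $1$. Refine
these cells to a periodic triangulation $\mathcal D$. It also refines $\mathcal D_1$.

Do this at each inner cusp. Triangulate the other polyhedra, and join different
triangulations of a face by flips, that is, by tetrahedra with angles $(\pi,0,0)$. We get
an angled spine of $Y$ of volume $\Vol(Y)$. It has the properties in
Definition~\ref{d:flat} at the outer cusp. Indeed, a diagonal of an original face gives a
region of zero width with total angle $\pi$ at each end, and subdivision preserves dihedral
angles. All other changes take place in the spots, with one spot around each inner cusp.

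\emph{Gluing along the inner tori.} Around an inner cusp this spine contains a torus, made
of the regions dual to the edges ending at the cusp. Walls are attached to the torus along
the graph $\Gamma_i$ dual to $\mathcal D$. The angles at a vertex of $\Gamma_i$ are those
of the corresponding triangle of $\mathcal D$.

Assign to each triangle of $\mathcal D$ the gradient of the affine function that agrees
with $\frac12\langle Gw,w\rangle$ at its vertices. These gradients are the vertices of the
convex subdivision Legendre dual to $\mathcal D_1$, which is $G\mathcal L$-periodic. Its
edges are perpendicular to the corresponding edges of $\mathcal D$. The diagonals of a cell
of $\mathcal D_1$ give a tree of edges of length zero, to which we assign the perpendicular
directions. This realizes $\Gamma_i$ on $\partial M_i$, in the right isotopy class, as a
geodesic graph whose exterior angles are the angles of the triangles of $\mathcal D$.

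Delete the regions of the torus, and continue the walls into $M_i$ by Lemma~\ref{l:walls}.
The result is a spine of $M$. By (a) the vertices of $\Gamma_i$ keep their angles. By (b)
the walls keep their angle sums, and by (c) the regions in $M_i$ satisfy the angle
condition. The volume is $\Vol(Y)+\sum_i\Vol(M_i)=\Vol(M)$. Only the spots have changed, so
the spine is flat.
\end{proof}

Together with Lemma~\ref{l:lune} and Theorem~\ref{t:TV}, this completes the proof of our
main result.

\begin{theorem}\label{t:main}
The inequality \eqref{main} holds for every oriented cusped hyperbolic 3-manifold of finite
volume, and for the exterior of every nontrivial knot in $S^3$.
\end{theorem}

\section{Colored Jones polynomials and quantum representations}\label{s:appl}

\subsection{Detection of the unknot}

Let $J_{K,m}(t)$ be the $m$th colored Jones polynomial of a zero-framed knot $K$,
normalized so that the unknot gives $(t^{m/2}-t^{-m/2})/(t^{1/2}-t^{-1/2})$ up to sign. Let
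$M$ be the exterior of $K$, and write $\Vol(K)=\Vol(M)$. The number $e^{\pi iN/2r}$ is a
primitive $4r$th root of unity. So for $r\ge3$ a theorem of Detcherry, Kalfagianni and Yang
\cite[Theorem~1.1]{DKY} gives
\begin{equation}\label{DKY}
\TV(M;N/r)=\frac{2\sin^2(\pi N/r)}r\sum_{m=1}^{r-1}\bigl|J_{K,m}(e^{2\pi iN/r})\bigr|^2 .
\end{equation}

\begin{corollary}\label{c:jones}
For every knot $K$ with $\Vol(K)>0$ there are constants $d$ and $C$ such that, for all
large odd $N$,
\[
\max_{1\le j\le d}\ \max_{1\le m\le1+2jN}\bigl|J_{K,m}(e^{\pi iN/(1+jN)})\bigr|
\ge N^{-C}e^{N\Vol(K)/4\pi}.
\]
In particular, $\limsup_{m\to\infty}\frac1m\log\max_{|t|=1}|J_{K,m}(t)|>0$.
\end{corollary}

This is immediate from \eqref{main} and \eqref{DKY}.

\begin{theorem}
A knot with the same colored Jones polynomials as the unknot is trivial. Consequently,
every nontrivial knot is distinguished from the unknot by some finite type invariant.
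\end{theorem}

\begin{proof}
We follow the deduction from the volume conjecture in \cite{MM}. For such a knot
$|J_{K,m}|\le m$ on the unit circle, so $\Vol(K)=0$ by Corollary~\ref{c:jones}. Then all
pieces of the exterior are Seifert fibered, and $K$ is obtained from the unknot by cablings
and connected sums. If such a knot is nontrivial, so is its Alexander polynomial: this
holds for torus knots, and it is preserved by the cabling and product formulas. But the
colored Jones polynomials determine the Alexander polynomial \cite{BG}. So $K$ is trivial.
The last statement follows because the Taylor coefficients of $J_{K,m}(e^x)$ are finite
type invariants.
\end{proof}

\subsection{Pseudo-Anosov mapping classes}

Let $\Sigma$ be a compact connected oriented surface with nonempty boundary. For a coloring
$\mathbf c$ of its boundary components, let $\rho_{r,\mathbf c}$ be the projective $SU(2)$
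quantum representation of its mapping class group at a primitive $4r$th root of unity
\cite{BHMV}. It preserves a nondegenerate Hermitian form. The order of an element does not
depend on the choice of root, since the roots are Galois conjugate.

\begin{theorem}
Let $\varphi$ be a pseudo-Anosov mapping class of $\Sigma$ that fixes the boundary. The set
of levels $r$ for which $\rho_{r,\mathbf c}(\varphi)$ has infinite order for some
$\mathbf c$ has positive lower density.
\end{theorem}

\begin{proof}
We use the argument of Detcherry and Kalfagianni \cite{DK}. The mapping torus $M_\varphi$
is hyperbolic by Thurston's theorem. Its Turaev--Viro invariant is the squared norm of its
Reshetikhin--Turaev vector \cite{BP,DKY}. In the orthonormal basis given by the colorings,
the coordinates of this vector are the traces, up to factors of modulus one. Thus, at the
root $e^{\pi iN/2r}$,
\[
\TV(M_\varphi;N/r)=\sum_{\mathbf c}|\operatorname{tr}\rho_{r,\mathbf c}(\varphi)|^2 .
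\]
The number of colorings and the dimensions are bounded by a polynomial in $r$. So by
\eqref{main}, for each large odd $N$ there is $j\le d$ such that at level $r=2+2jN$ some
$\rho_{r,\mathbf c}(\varphi)$ has an eigenvalue of modulus at least
$N^{-C'}e^{N\Vol(M_\varphi)/4\pi}>1$. Its determinant has modulus one, so no power of it is
a scalar. Each level arises from at most $d$ values of $N$. Hence these levels have lower
density at least $1/4d^2$.
\end{proof}

\section{Conclusion}

We have shown that an angle structure of volume $v$ forces the Turaev--Viro invariants to
grow at a rate at least proportional to $v$, and that every nontrivial knot exterior
carries an angle structure whose volume is that of its hyperbolic pieces. As a result the
colored Jones polynomials detect the unknot, and every pseudo-Anosov class on a surface
with boundary has infinite order in infinitely many quantum representations. The argument
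used both halves of the modular double: one supplied the difference equation, and the other
the state sums.

Three things remain open. The method does not single out one sequence of roots of unity,
which would be needed for the lower bound in the volume conjecture as usually stated, and
for infinite order at all large levels. It gives no upper bound. Finally,
Proposition~\ref{p:depth} requires an ideal triangulation, so closed manifolds and closed
surfaces are not covered. Theorem~\ref{t:gen} would apply to them once a state sum of
positive depth is found.

\begin{thebibliography}{99}\small
\bibitem{AK} J.~E.~Andersen, R.~Kashaev, A TQFT from quantum Teichm\"uller theory,
\emph{Comm. Math. Phys.} 330 (2014).
\bibitem{AMU} J.~E.~Andersen, G.~Masbaum, K.~Ueno, Topological quantum field theory and the
Nielsen--Thurston classification of $M(0,4)$, \emph{Math. Proc. Cambridge Philos. Soc.} 141
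(2006).
\bibitem{BG} D.~Bar-Natan, S.~Garoufalidis, On the Melvin--Morton--Rozansky conjecture,
\emph{Invent. Math.} 125 (1996).
\bibitem{BDKY} G.~Belletti, R.~Detcherry, E.~Kalfagianni, T.~Yang, Growth of quantum
$6j$-symbols and applications to the volume conjecture, \emph{J. Differential Geom.} 120
(2022).
\bibitem{BP} R.~Benedetti, C.~Petronio, On Roberts' proof of the Turaev--Walker theorem,
\emph{J. Knot Theory Ramifications} 5 (1996).
\bibitem{BD} S.~Bettin, S.~Drappeau, Modularity and value distribution of quantum
invariants of hyperbolic knots, \emph{Math. Ann.} 382 (2022).
\bibitem{BHMV} C.~Blanchet, N.~Habegger, G.~Masbaum, P.~Vogel, Topological quantum field
theories derived from the Kauffman bracket, \emph{Topology} 34 (1995).
\bibitem{Bu} R.~Budney, JSJ-decompositions of knot and link complements in $S^3$,
\emph{Enseign. Math.} 52 (2006).
\bibitem{ChF} L.~Chekhov, V.~Fock, A quantum Teichm\"uller space, \emph{Theoret. and Math.
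Phys.} 120 (1999).
\bibitem{ChM} L.~Chekhov, M.~Mazzocco, Quantum ordering for quantum geodesic functions of
orbifold Riemann surfaces, arXiv preprint (2013).
\bibitem{CY} Q.~Chen, T.~Yang, Volume conjectures for the Reshetikhin--Turaev and the
Turaev--Viro invariants, \emph{Quantum Topol.} 9 (2018).
\bibitem{De} R.~Detcherry, The Andersen--Masbaum--Ueno conjecture for the derived subgroup
of the Johnson kernel, arXiv:2603.29397.
\bibitem{DK} R.~Detcherry, E.~Kalfagianni, Quantum representations and monodromies of
fibered links, \emph{Adv. Math.} 351 (2019).
\bibitem{DKY} R.~Detcherry, E.~Kalfagianni, T.~Yang, Turaev--Viro invariants, colored Jones
polynomials, and volume, \emph{Quantum Topol.} 9 (2018).
\bibitem{EJ} J.~K.~Egsgaard, S.~F.~J{\o}rgensen, The homological content of the Jones
representations at $q=-1$, \emph{J. Knot Theory Ramifications} 25 (2016).
\bibitem{EP} D.~B.~A.~Epstein, R.~C.~Penner, Euclidean decompositions of noncompact
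hyperbolic manifolds, \emph{J. Differential Geom.} 27 (1988).
\bibitem{Fa} L.~D.~Faddeev, Discrete Heisenberg--Weyl group and modular group, \emph{Lett.
Math. Phys.} 34 (1995).
\bibitem{GK} S.~Garoufalidis, R.~Kashaev, Evaluation of state integrals at rational points,
\emph{Commun. Number Theory Phys.} 9 (2015).
\bibitem{GZ} S.~Garoufalidis, D.~Zagier, Knots, perturbative series and quantum modularity,
\emph{SIGMA} 20 (2024).
\bibitem{GS} F.~Gu\'eritaud, S.~Schleimer, Canonical triangulations of Dehn fillings,
\emph{Geom. Topol.} 14 (2010).
\bibitem{Ka1} R.~Kashaev, The hyperbolic volume of knots from the quantum dilogarithm,
\emph{Lett. Math. Phys.} 39 (1997).
\bibitem{Ka2} R.~Kashaev, Quantization of Teichm\"uller spaces and the quantum dilogarithm,
\emph{Lett. Math. Phys.} 43 (1998).
\bibitem{KL} L.~Kauffman, S.~Lins, \emph{Temperley--Lieb recoupling theory and invariants
of 3-manifolds}, Princeton University Press, 1994.
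\bibitem{KLS} S.~Kharchev, D.~Lebedev, M.~Semenov-Tian-Shansky, Unitary representations of
$U_q(\mathfrak{sl}(2,\RR))$, the modular double and the multiparticle $q$-deformed Toda
chains, \emph{Comm. Math. Phys.} 225 (2002).
\bibitem{KM} P.~Kronheimer, T.~Mrowka, Khovanov homology is an unknot-detector, \emph{Publ.
Math. IH\'ES} 113 (2011).
\bibitem{LMSWY} T.~Liu, S.~Ming, X.~Sun, B.~Wu, T.~Yang, Turaev--Viro invariant from the
modular double of $U_q\mathfrak{sl}(2;\RR)$, preprint (2025).
\bibitem{MS} J.~March\'e, R.~Santharoubane, Asymptotics of quantum representations of
surface groups, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021).
\bibitem{Ma} S.~Matveev, \emph{Algorithmic topology and classification of 3-manifolds},
Springer, 2003.
\bibitem{MM} H.~Murakami, J.~Murakami, The colored Jones polynomials and the simplicial
volume of a knot, \emph{Acta Math.} 186 (2001).
\bibitem{Oh} T.~Ohtsuki, On the asymptotic expansion of the Kashaev invariant of the $5_2$
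knot, \emph{Quantum Topol.} 7 (2016).
\bibitem{PP} C.~Petronio, J.~Porti, Negatively oriented ideal triangulations and a proof of
Thurston's hyperbolic Dehn filling theorem, \emph{Expo. Math.} 18 (2000).
\bibitem{Ru} S.~Ruijsenaars, First order analytic difference equations and integrable
quantum systems, \emph{J. Math. Phys.} 38 (1997).
\bibitem{Sch} H.~Schubert, \"Uber eine numerische Knoteninvariante, \emph{Math. Z.} 61
(1954).
\bibitem{TeV} J.~Teschner, G.~Vartanov, $6j$ symbols for the modular double, quantum
hyperbolic geometry, and supersymmetric gauge theories, \emph{Lett. Math. Phys.} 104
(2014).
\bibitem{TV} V.~Turaev, O.~Viro, State sum invariants of 3-manifolds and quantum
$6j$-symbols, \emph{Topology} 31 (1992).
\bibitem{We} K.~Wegschaider, \emph{Computer generated proofs of binomial multi-sum
identities}, diploma thesis, Linz, 1997.
\bibitem{WZ} H.~Wilf, D.~Zeilberger, An algorithmic proof theory for hypergeometric
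(ordinary and ``$q$'') multisum/integral identities, \emph{Invent. Math.} 108 (1992).
\bibitem{Za} D.~Zagier, Quantum modular forms, in \emph{Quanta of maths}, Clay Math. Proc.
11 (2010).
\end{thebibliography}

\end{document}
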